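# Area as the Curvature of a Hilbert Module over $\mathbb C[z_1,\dots,z_d]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Gauss–Bonnet formula is proved for the Hardy module of an analytic curve in the unit ball of $\mathbb C^d$: the trace of the defect operator is the area of the curve divided by $\pi$. No regularity is assumed at the sphere. It follows that, for every $d$, a curve of finite area is the zero set of finitely many multipliers of the Drury–Arveson space, and hence of finitely many bounded holomorphic functions. For $d=2$ one multiplier suffices, and the area is a secondary curvature of the quotient module.

**Contents**

Introduction
1. The Hardy module of a curve
2. Determinants of multipliers
3. Spectrum and area
4. Divisors in dimension two
5. Secondary curvature
6. Examples

References

## Introduction

Fix $d\ge2$, and let $T_1,\dots,T_d$ be commuting operators on a separable Hilbert space $H$ with $\sum T_iT_i^*\le1$. Following Arveson [4], we call $H$ a *Hilbert module*, and we put
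$$
\phi(A)=\sum_i T_iAT_i^*,\qquad D=1-\phi(1),\qquad \tau_H(n)=\operatorname{trace}\,(1-\phi^n(1)).
$$
The module is *pure* if $\phi^n(1)\downarrow0$. For $z$ in the open unit ball $B_d$, let $T(z)=\sum\bar z_iT_i$ and
$$
F(z)=D^{1/2}(1-T(z)^*)^{-1}(1-T(z))^{-1}D^{1/2}.
$$
We write $\operatorname{sp}(H)$ for the set of $b\in B_d$ such that some $h\ne0$ satisfies $T_i^*h=\bar b_ih$ for all $i$.

The basic example is the Drury–Arveson space $H^2$, whose kernel functions are $k_w(z)=(1-\langle z,w\rangle)^{-1}$. A *multiplier* always means a multiplier of $H^2$. It is *contractive* if its operator norm is at most $1$. A contractive multiplier is holomorphic and bounded by $1$ on $B_d$.

When $D$ has finite rank, Arveson's curvature $K(H)$ is the limit of $d!\,\tau_H(n)/n^d$. He identified it with an Euler characteristic for pure graded modules. Greene, Richter and Sundberg [17] proved that it is an integer for all pure modules; see [16], [24] for later forms of the formula.

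This invariant vanishes on every proper quotient of $H^2$. For such cases Arveson introduced a degree and a multiplicity $\mu(H)$, and he left the operator-theoretic meaning of $\mu(H)$ open [4, §7]. Both are defined by ranks, so they detect only polynomial relations. We will find what the *trace* measures in degree one, and it turns out to be area.

By a *curve* we mean a nonempty closed analytic subset $V\subseteq B_d$ of pure dimension one. It may have infinitely many components, infinite genus, and arbitrary behavior at the sphere. Let
$$
\alpha(V)=\frac1\pi\operatorname{Area}(V).
$$

**Theorem A.** *Every curve $V$ of finite area carries a pure Hilbert module $W$, whose operators satisfy $\sum Z_i^*Z_i=1$, such that*
$$
\operatorname{sp}(W)=V,\qquad \tau_W(n)=n\,\alpha(V),\quad n=1,2,\dots.
$$
*Conversely, let $H$ be a Hilbert module with $\sum T_i^*T_i=1$ and $\operatorname{trace}D<\infty$. Then $\operatorname{sp}(H)$ is an analytic set of dimension at most one, and every curve $V\subseteq\operatorname{sp}(H)$ has $\alpha(V)\le\operatorname{trace}D$.*

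The main consequence is a statement of function theory. Let $\theta_a$ be the involutive automorphism of $B_d$ that exchanges $0$ and $a$.

**Theorem B.** *Every curve $V\subseteq B_d$ of finite area is the set of common zeros of $d+1$ multipliers. For each $a\notin V$ there is a contractive multiplier $\psi$ vanishing on $V$, with $\psi(a)\ne0$ and*
$$
|\psi(a)|^2\ge1-\alpha(\theta_aV).
$$

The estimate does not involve $d$, and it is sharp. The hypothesis is also sharp in two ways (section 6). Area cannot be damped by a radial weight decreasing to zero at the sphere, and finite volume is insufficient for sets of dimension two or more.

In two variables one can prescribe multiplicities.

**Theorem C.** *Let $\sum m_jV_j$ be an effective divisor in $B_2$ with $\sum m_j\alpha(V_j)<\infty$. Then it is the divisor of a contractive multiplier.*

The closest earlier result is due to Berndtsson [9]. By solving the $\partial\bar\partial$-equation, he showed that a divisor of finite area in $B_2$ is the divisor of a bounded holomorphic function, and that the analogous statement fails in $B_3$. Theorem C places the function in the much smaller multiplier algebra. Theorem B treats curves of arbitrary codimension, and for $d\ge3$ we do not know of an earlier proof even for bounded functions.

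Zero sets of multipliers are the varieties that underlie complete Pick algebras [12]. Curves that are smooth and transversal at the sphere were studied in this connection in [2], [3], [19]. The recent proofs of the Arveson–Douglas conjecture [10], [13], [14] concern submodules generated by polynomials, and we make no use of them.

Finally, let $H_V$ be the quotient of $H^2$ by the submodule of functions that vanish on $V$. Let $\sigma$ be normalized measure on the sphere.

**Theorem D.** *For every curve $V\subseteq B_d$ one has $\liminf_n\tau_{H_V}(n)/n\ge\alpha(V)$. If $d=2$, then, whether or not the area is finite,*
$$
\alpha(V)=\liminf_{n\to\infty}\frac{\tau_{H_V}(n)}n=\lim_{r\uparrow1}\frac{1}{-\log(1-r^2)}\int_{\partial B_2}\operatorname{trace}F(r\zeta)\,d\sigma(\zeta).
$$

Arveson obtains $K(H)$ from the same integral with the factor $1-r^2$. Theorem D evaluates the next term, which is logarithmic. We do not prove that $\tau_{H_V}(n)/n$ converges, nor the equality for $H_V$ when $d\ge3$.

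Several ideas are borrowed. The module $W$ is a Hardy space defined by an exhaustion, as in Poletsky and Stessin [22]. Relations between area and traces of commutators go back to Berger and Shaw [8], Helton and Howe [18], and Carey and Pincus [11]; see [15], [21] for tuples. Section 2 adapts the determinants of characteristic functions used in one variable by Sz.-Nagy and Foiaș and by Bercovici and Voiculescu [7]. Section 4 is in the spirit of the determinantal representations of [20]. What joins these ideas here is the pointwise estimate of Lemma 1.3, which controls the trace without any information about the boundary of $V$.

## 1. The Hardy module of a curve

Let $z=(z_1,\dots,z_d):X\to V$ be the normalization of a curve $V$. Thus $X$ is a Riemann surface, possibly disconnected, and $z$ is proper and injective off a discrete set. Put $s=|z|^2$ and $dd^c=\frac i{2\pi}\partial\bar\partial$, so that $\alpha(V)=\int_Xdd^cs$.

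The letter $t$ will denote a regular value of $s$. The set $X_t=\{s<t\}$ is relatively compact and has smooth boundary. On that boundary, $\nu_t=d^cs$ is a positive measure of mass $\int_{X_t}dd^cs\le\alpha(V)$.

Suppose $v$ is smooth, while $g$ is smooth except for finitely many logarithmic poles and vanishes on $\partial X_t$. Green's formula reads
$$
\int_{\partial X_t}v\,d^cg=\int_{X_t}(v\,dd^cg-g\,dd^cv).\tag{1.1}
$$
For holomorphic $f$, the choice $v=|f|^2$, $g=s-t$ gives
$$
\int|f|^2d\nu_t=\int_{X_t}|f|^2dd^cs+\int_{X_t}(t-s)\,dd^c|f|^2,
$$
which increases with $t$. The *Hardy module* $W$ consists of the holomorphic functions on $X$ for which
$$
\|f\|^2=\lim_{t\uparrow1}\int|f|^2d\nu_t<\infty.\tag{1.2}
$$

**Lemma 1.3.** *For $f\in W$ and $x\in X$, one has $(1-s(x))\,|f(x)|^2\le\|f\|^2$.*

*Proof.* Put $b=z(x)$, take $t>|b|^2$, and let
$$
g=\log\big|\theta_{b/\sqrt t}(z/\sqrt t)\big|^2=\log\Big(1-\frac{(t-|b|^2)(t-s)}{|t-\langle z,b\rangle|^2}\Big).
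$$
This function is negative on $X_t$ and vanishes on the boundary. It is subharmonic, with $dd^cg\ge\delta_x$. On the boundary,
$$
d^cg=\frac{t-|b|^2}{|t-\langle z,b\rangle|^2}\,d\nu_t.
$$
Apply (1.1) to $v=|(t-\langle z,b\rangle)f|^2$. Both terms on the right are nonnegative, and the first is at least $v(x)$. Hence
$$
(t-|b|^2)\int|f|^2d\nu_t\ge(t-|b|^2)^2|f(x)|^2.
$$
Now let $t\uparrow1$. ∎

By the lemma, Cauchy sequences in $W$ converge locally uniformly. It follows that $W$ is a separable Hilbert space with bounded point evaluations. Let $e_x\in W$ represent evaluation at $x$, and let $Z_i$ be multiplication by $z_i$.

**Proposition 1.4.** *If $\alpha(V)<\infty$, then $W$ is a pure Hilbert module with*
$$
\sum Z_i^*Z_i=1,\qquad V\subseteq\operatorname{sp}(W),\qquad\operatorname{trace}D\le\alpha(V).
$$

*Proof.* Since $s=t$ on the support of $\nu_t$, formula (1.2) gives $\sum\|z_if\|^2=\|f\|^2$. The Schwarz inequality gives $\|\sum z_if_i\|^2\le\sum\|f_i\|^2$.

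Finite area means that $1\in W$, so $e_x\ne0$. The relation $Z_i^*e_x=\overline{z_i(x)}e_x$ shows that $V\subseteq\operatorname{sp}(W)$. It also gives $\langle\phi^n(1)e_x,e_x\rangle=s(x)^n\|e_x\|^2\to0$, and so $W$ is pure.

Let $(u_j)$ be an orthonormal basis of $W$, and put $f_j=D^{1/2}u_j$. By Lemma 1.3,
$$
\sum_j|f_j(x)|^2=\langle De_x,e_x\rangle=(1-s(x))\|e_x\|^2\le1.
$$
Therefore, for every $m$,
$$
\sum_{j\le m}\|f_j\|^2=\lim_{t\uparrow1}\int\sum_{j\le m}|f_j|^2d\nu_t\le\alpha(V).
$$
The left side increases to $\operatorname{trace}D$. ∎

## 2. Determinants of multipliers

In this section $H$ is any Hilbert module with $\operatorname{trace}D<\infty$. We will use the fact that a pointwise limit of contractive multipliers is a contractive multiplier.

**Lemma 2.1.** *Let $\Psi$ be a contractive multiplier of $H^2\otimes E$, where $E$ is separable, and suppose that $\Psi(z)-1$ is of trace class for each $z$. Then $\det\Psi$ is a contractive multiplier.*

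*Proof.* First let $\dim E=n<\infty$. On $H^2\otimes E^{\otimes n}$, let $\Psi_j$ act as $\Psi$ on $H^2$ and the $j$th copy of $E$. The contraction $\Psi_1\cdots\Psi_n$ is multiplication by $\Psi(z)^{\otimes n}$. Its restriction to $H^2\otimes\bigwedge^nE$ is multiplication by $\det\Psi(z)$.

In general, compress $\Psi$ by finite rank projections $P_n\uparrow1$. Since $P_n(\Psi(z)-1)P_n\to\Psi(z)-1$ in trace norm, the determinants converge pointwise. ∎

Since $D$ is compact, $1-D=\sum T_iT_i^*$ is invertible exactly when $0\notin\operatorname{sp}(H)$. Put
$$
B(z)=\sum_iT_i(T_i^*-\bar z_i)=1-D-T(z).\tag{2.2}
$$

**Proposition 2.3.** *If $0\notin\operatorname{sp}(H)$, then*
$$
\psi(z)=\det(1-D)^{-1/2}\det\big(1-(1-T(z)^*)^{-1}D\big)
$$
*is a contractive multiplier, with $\psi(0)>0$ and $\psi(0)^2=\det(1-D)\ge1-\operatorname{trace}D$. It vanishes at $z$ if and only if $\ker B(z)\ne0$. In particular, it vanishes on $\operatorname{sp}(H)$.*

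*Proof.* We may suppose $D\ne0$. Let $E$ be the closure of the range of $D$. By [4, Proposition 4.3 and its corollary], which hold for arbitrary rank, there is a contractive operator-valued multiplier $\Phi$, mapping into $E$, with
$$
\Phi(z)\Phi(z)^*=1-(1-|z|^2)F(z).
$$
Polarize this identity and set the second variable equal to $0$. This gives
$$
\Phi(z)\Phi(0)^*=1-D^{1/2}(1-T(z)^*)^{-1}D^{1/2}\quad\text{on }E.
$$
In particular $U=\Phi(0)^*(1-D)^{-1/2}$ is an isometry, so $\Psi=\Phi U$ is a contractive multiplier of $H^2\otimes E$. It satisfies the hypothesis of Lemma 2.1, and $\det\Psi=\psi$.

The value $\psi(0)$ is read off from the formula. Finally, $\overline{\psi(z)}$ is a positive constant times the determinant of $B(z)(1-T(z))^{-1}$, which identifies the zeros. ∎

To move the base point we use the identity [23, §2.2]
$$
1-\langle\theta_a(z),\theta_a(w)\rangle=\frac{(1-|a|^2)(1-\langle z,w\rangle)}{(1-\langle z,a\rangle)(1-\langle a,w\rangle)}.
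$$
A function $\psi$ is a contractive multiplier exactly when $(1-\psi(z)\overline{\psi(w)})/(1-\langle z,w\rangle)$ is a positive kernel. Hence composition with $\theta_a$ preserves contractive multipliers.

Substitute $T$ for $z$ on the left and $T^*$ for $\bar w$ on the right. We find that $\theta_a(T)$ defines a Hilbert module, with defect operator
$$
D_a=(1-|a|^2)(1-T(a))^{-1}D(1-T(a)^*)^{-1}.
$$
Thus
$$
\operatorname{trace}D_a=(1-|a|^2)\operatorname{trace}F(a).\tag{2.4}
$$
Because $\theta_a$ is an involution, the spectrum of the new module is $\theta_a(\operatorname{sp}H)$. Applying Proposition 2.3 to it and composing with $\theta_a$, we obtain the following.

**Corollary 2.5.** *For each $a\in B_d\setminus\operatorname{sp}(H)$ there is a contractive multiplier $\psi$ vanishing on $\operatorname{sp}(H)$, with $\psi(a)\ne0$ and $|\psi(a)|^2\ge1-\operatorname{trace}D_a$. In particular, $\operatorname{sp}(H)$ is an analytic set.*

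## 3. Spectrum and area

The results so far allow $\operatorname{sp}(W)$ to be larger than $V$. We now show that the trace of $D$ leaves no room for further curves, and then we remove isolated points. The first lemma belongs to the theory of principal functions [11], [18]; we include a direct proof.

**Lemma 3.1.** *Let $T$ be an operator on a separable Hilbert space such that $C=T^*T-TT^*$ is positive and of trace class. Then*
$$
\int_{\mathbb C}\dim\ker(T-\lambda)^*\,dA(\lambda)\le\pi\operatorname{trace}C.
$$

*Proof.* For $\epsilon>0$ put
$$
P=(T-\lambda)(T-\lambda)^*+\epsilon,\qquad Q=(T-\lambda)^*(T-\lambda)+\epsilon=P+C.
$$
The operator $\Pi=\epsilon(P^{-1}-Q^{-1})=\epsilon P^{-1}CQ^{-1}$ is positive. Let $R(\lambda)=(T-\lambda)^*P^{-1}$. Since $(T-\lambda)^*P^{-1}(T-\lambda)=1-\epsilon Q^{-1}$, we have
$$
\frac{\partial R}{\partial\bar\lambda}=-P^{-1}+(T-\lambda)^*P^{-1}(T-\lambda)P^{-1}=-\epsilon Q^{-1}P^{-1}.
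$$
Hence $\operatorname{trace}\Pi=-\partial_{\bar\lambda}\operatorname{trace}(CR)$. At infinity $R=-1/\lambda+O(|\lambda|^{-2})$, so Stokes' theorem gives
$$
\int\operatorname{trace}\Pi\,dA=\pi\operatorname{trace}C.
$$

As $\epsilon\downarrow0$, the operators $\epsilon P^{-1}$ and $\epsilon Q^{-1}$ converge strongly to the projections on $\ker(T-\lambda)^*$ and $\ker(T-\lambda)$. Since $C\ge0$, distinct eigenspaces of $T$ are orthogonal. Thus the second kernel is zero for all but countably many $\lambda$. Fatou's lemma, applied to the trace and then to the integral, finishes the proof. ∎

*Proof of the converse part of Theorem A.* By Athavale's theorem [5], a commuting tuple with $\sum T_i^*T_i=1$ is the restriction of a commuting normal tuple to an invariant subspace. Hence each $C_i=T_i^*T_i-T_iT_i^*$ is positive, and $\sum C_i=D$.

Joint eigenvectors for distinct points are linearly independent. Therefore
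$$
\dim\ker(T_i-\lambda)^*\ge\#\{b\in\operatorname{sp}(H):b_i=\lambda\}.
$$
The set $\operatorname{sp}(H)$ is analytic by Corollary 2.5. If it had dimension at least two, then for some $i$ the right side would be infinite on an open set of $\lambda$. This contradicts Lemma 3.1.

For a curve $V\subseteq\operatorname{sp}(H)$, the change of variables formula gives
$$
\alpha(V)=\frac1\pi\sum_i\int\#\{b\in V:b_i=\lambda\}\,dA(\lambda)\le\sum_i\operatorname{trace}C_i=\operatorname{trace}D.\tag{3.2}
$$
∎

We next need the solution of Gleason's problem for multipliers: a multiplier $f$ with $f(0)=0$ can be written as $\sum z_if_i$ with multipliers $f_i$. This is a case of the factorization theorem of [6]. By iteration, a multiplier that vanishes to order $k$ at $0$ has the form $\sum_{|\beta|=k}z^\beta f_\beta$ with multipliers $f_\beta$.

**Lemma 3.3.** *Let $I$ be the ideal of multipliers vanishing on a set $V\subseteq B_d$, and let $Y$ be the set of common zeros of $I$. No point outside $V$ is an isolated point of $Y$.*

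*Proof.* Suppose there is such a point. After an automorphism we may take it to be $0$. By the local Nullstellensatz, for some $k$ every monomial $z^\beta$ of degree $k$ lies in the ideal of germs at $0$ generated by $I$.

Replace the coefficient germs by Taylor polynomials. Then $z^\beta$ differs from an element of $I$ by a multiplier that vanishes to order $k+1$. Consequently
$$
z^\beta=\sum_{|\gamma|=k}c_{\beta\gamma}(z)\,z^\gamma\qquad(z\in V),
$$
where the $c_{\beta\gamma}$ are multipliers vanishing at $0$.

At a point of $V$ the vector $(z^\beta)_{|\beta|=k}$ is nonzero and is fixed by the matrix $c(z)$. Thus $\det(1-c)\in I$. This function equals $1$ at $0$, a contradiction. ∎

*Proof of Theorems A and B.* Let $W$ be the Hardy module of $V$. The one-dimensional part $V'$ of $\operatorname{sp}(W)$ contains $V$. By (3.2) and Proposition 1.4,
$$
\alpha(V')\le\operatorname{trace}D\le\alpha(V).
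$$
Every irreducible curve has positive area. Hence $V'=V$ and $\operatorname{trace}D=\alpha(V)$.

Since $\sum Z_i^*Z_i=1$, the map $\phi$ preserves the trace. This gives
$$
\tau_W(n)=\sum_{m<n}\operatorname{trace}\phi^m(D)=n\,\alpha(V).
$$

Let $I$ and $Y$ be as in Lemma 3.3. Corollary 2.5 shows that $V\subseteq Y\subseteq\operatorname{sp}(W)$. All points of $\operatorname{sp}(W)\setminus V$ are isolated, so the lemma gives $Y=V$.

Suppose now that $b\notin V$ and $Z_i^*h=\bar b_ih$ for all $i$. Choose $\psi\in I$ with $\psi(b)\ne0$, and put $\psi_r(z)=\psi(rz)$. By (1.2), multiplication by a holomorphic function on $B_d$ has norm at most its supremum. Approximating $\psi_r$ uniformly by polynomials, we get
$$
\langle\psi_rf,h\rangle=\psi(rb)\langle f,h\rangle\qquad(f\in W).
$$
As $r\uparrow1$, the functions $\psi_rf$ remain bounded in $W$ and tend to $0$ pointwise on $X$, hence weakly. Thus $h=0$. So $\operatorname{sp}(W)=V$, and Theorem A is proved.

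The curve $\theta_aV$ also has finite area, since $\theta_a$ is smooth on the closed ball. If $a\notin V$, the spectrum of its Hardy module omits $0$. Proposition 2.3, followed by composition with $\theta_a$, gives the estimate in Theorem B.

Finally, choose $\psi_1,\psi_2,\dots\in I$ inductively. Consider the irreducible components of $\{\psi_1=\dots=\psi_k=0\}$ that are not contained in $V$, and pick a point outside $V$ on each. There are countably many such points. By Baire's theorem in the Banach space $I$, some $\psi_{k+1}\in I$ vanishes at none of them. The dimension of these components drops at each step, so none remain after $d+1$ steps. ∎

*Remark.* For $W$, equality holds throughout (3.2). Therefore, for each $i$ and almost every $\lambda$,
$$
\dim\ker(Z_i-\lambda)^*=\#\{b\in V:b_i=\lambda\}<\infty.\tag{3.4}
$$

## 4. Divisors in dimension two

For $d=2$ the determinant of section 2 has no superfluous zeros.

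**Proposition 4.1.** *Let $V\subseteq B_2$ be a curve of finite area with $0\notin V$. Let $\psi$ be the multiplier that Proposition 2.3 assigns to its Hardy module. Then $\psi$ vanishes exactly on $V$, and to order one along each component.*

*Proof.* Let $Z:W^2\to W$ be the row $(Z_1,Z_2)$, and let $Jg=(-Z_2g,Z_1g)$.

If $z_1f_1+z_2f_2=0$ on $X$, then $g=f_2/z_1=-f_1/z_2$ is holomorphic, because $z$ has no zero on $X$. Also $s|g|^2=|f_1|^2+|f_2|^2$, so $g\in W$. Thus $\ker Z=\operatorname{ran}J$. Since $ZZ^*=1-D$ is invertible, every $y\in W^2$ has the form
$$
y=Z^*(1-D)^{-1}Zy+Jg.\tag{4.2}
$$

For $b\in B_2$ define
$$
\begin{aligned}
\partial_bh&=\big((Z_1^*-\bar b_1)h,\ (Z_2^*-\bar b_2)h\big),\\
\delta_b(y_1,y_2)&=(Z_1^*-\bar b_1)y_2-(Z_2^*-\bar b_2)y_1.
\end{aligned}
$$
Then $\delta_b\partial_b=0$ and $Z\partial_b=B(b)$. The relation $Z_1^*Z_1+Z_2^*Z_2=1$ shows that
$$
\delta_bJ=1-\bar b_1Z_1-\bar b_2Z_2,
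$$
which is invertible. Put $y=\partial_bh$ in (4.2), apply $\delta_b$, and solve for $g$. The result is
$$
\partial_b=L(b)B(b),\qquad L(b)=\big(1-J(\delta_bJ)^{-1}\delta_b\big)Z^*(1-D)^{-1}.\tag{4.3}
$$
Hence $\ker B(b)=\ker\partial_b$, and the zero set of $\psi$ is $\operatorname{sp}(W)=V$.

Suppose that $\psi$ vanishes to order at least two along a component $V_0$. We may assume that $z_1$ is not constant on $V_0$. Fix $b\in V_0$, and for small real $\epsilon$ put $b_\epsilon=b+(0,\epsilon)$. Then $\psi(b_\epsilon)=O(\epsilon^2)$ and $B(b_\epsilon)=B(b)-\epsilon Z_2$.

We claim that the root space of $Z_2^*$ for $\bar b_2$, inside $\ker(Z_1-b_1)^*$, has dimension at least two. This is clear if $\dim\ker B(b)\ge2$. Otherwise let $h_0$ span that kernel. If $Z_2h_0$ were outside the range of $B(b)$, a Schur complement would show that the determinant has a simple zero at $\epsilon=0$. So there is $h_1$ with $B(b)h_1=Z_2h_0$, that is,
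$$
B(b_\epsilon)(h_0+\epsilon h_1)=O(\epsilon^2).
$$
By (4.3) the same holds with $\partial_{b_\epsilon}$ in place of $B(b_\epsilon)$. Comparing first order terms gives
$$
(Z_1^*-\bar b_1)h_1=0,\qquad(Z_2^*-\bar b_2)h_1=h_0,
$$
which proves the claim.

Root spaces for distinct eigenvalues are independent. Thus (3.4) fails for every $\lambda$ in the open set $z_1(V_0)$, a contradiction. ∎

*Proof of Theorem C.* After an automorphism we may assume that $0$ lies on no $V_j$. Let $\psi_j$ be the multiplier of Proposition 4.1 for $V_j$. Then $0\le1-\psi_j(0)\le\alpha(V_j)$, and the Schwarz lemma gives
$$
|1-\psi_j(z)|\le\frac{1+|z|}{1-|z|}\,\alpha(V_j).
$$
Hence $\prod\psi_j^{m_j}$ converges absolutely and locally uniformly, and its divisor is $\sum m_jV_j$. It is a pointwise limit of contractive multipliers. ∎

## 5. Secondary curvature

Identify $H_V$ with the closed span of $\{k_w:w\in V\}$, and let $P_V$ be the projection onto it. Let $N$ be the number operator of $H^2$, and let $E_n$ be the projection onto the polynomials of degree less than $n$. The defect operator of $H_V$ is $P_VE_1P_V$. Consequently
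$$
\operatorname{trace}F(a)=\|P_Vk_a\|^2,\qquad\tau_{H_V}(n)=\operatorname{trace}(P_VE_n).
$$
We write $F_W$ for the function $F$ of the Hardy module.

**Proposition 5.1.** *If $\alpha(V)<\infty$, then $\|P_Vk_a\|^2\le\operatorname{trace}F_W(a)$ for every $a\in B_d$.*

*Proof.* By (2.4), the assertion is that $\|P_Vk_a\|^2\le\|k_a\|^2\operatorname{trace}D_a$. For $a\in V$ this holds because $D_a$ has the eigenvalue $1$.

For $a\notin V$, take $\psi$ from Corollary 2.5. The function $\psi k_a$ is orthogonal to $H_V$, has norm at most $\|k_a\|$, and has inner product $\psi(a)\|k_a\|^2$ with $k_a$. Hence $\|(1-P_V)k_a\|\ge|\psi(a)|\,\|k_a\|$, which gives the estimate. ∎

For the lower bound we replace $V$ by a dilate of a compact piece of it. The comparison with the Riesz projection in the following proof is a familiar device for transversal curves; compare [3].

**Proposition 5.2.** *For every curve $V$, one has $\liminf_n\tau_{H_V}(n)/n\ge\alpha(V)$.*

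*Proof.* Choose a regular value $t=r^2$ such that $X_t\ne\emptyset$ and the sphere of radius $r$ contains no singular point of $V$. Then $\gamma=z/r$ embeds $\partial X_t$ in the unit sphere. Parametrize its components by the measure $du=d\nu_t/t$. This gives $\langle\gamma',\gamma\rangle=2\pi i$, and the total length is $\ell=t^{-1}\int_{X_t}dd^cs$.

For $g\in L^2(du)$, define a holomorphic function on $B_d$ by $Cg=\int k_{\gamma(u)}\,g(u)\,du$. For $\rho=e^{-\epsilon}$ with $0<\epsilon\le1$,
$$
\|\rho^{N/2}Cg\|^2=\langle S_\rho g,g\rangle,
$$
where $S_\rho$ has kernel $(1-\rho\langle\gamma(v),\gamma(u)\rangle)^{-1}$.

On a component of length $\lambda$, put $\omega=\epsilon-2\pi i(v-u)$, with $|v-u|\le\lambda/2$. Let $R_\rho$ act on that component with the kernel
$$
\frac1{\lambda(1-e^{-\omega/\lambda})}=\frac1\lambda\sum_{j\ge0}\rho^{j/\lambda}e^{2\pi ij(v-u)/\lambda}.
$$
Then $0\le R_\rho\le1$. The denominators of the two kernels are both $\omega+O(|\omega|^2)$. Away from the diagonal both kernels are bounded uniformly in $\rho$, since $\gamma$ is injective. Hence $S_\rho-R_\rho$ has a uniformly bounded kernel.

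Letting $\rho\uparrow1$, we find that $C$ is bounded from $L^2$ to $H^2$, and that $S=C^*C$ is a projection plus a Hilbert–Schmidt operator. By the minimax principle, $(S-1)_+$ is Hilbert–Schmidt.

Let $P$ be the projection onto the closure of the range of $C$, and put $h(x)=\min(1,1/x)$, with $h(0)=1$. Then $Ch(S)C^*\le P$ and $0\le1-h(S)\le(S-1)_+$. The operator $S_n=C^*E_nC$ satisfies $0\le S_n\le S$ and $\operatorname{trace}S_n=n\ell$. Therefore
$$
\begin{aligned}
\operatorname{trace}(PE_n)&\ge\operatorname{trace}(S_nh(S))\\
&\ge n\ell-\|S_n\|_2\,\|(S-1)_+\|_2=n\ell-O(\sqrt n).
\end{aligned}\tag{5.3}
$$

It remains to undo the dilation. The function $r^NCg=\int k_{r\gamma(u)}g(u)\,du$ belongs to $H_V$. For every nonzero $f\in H^2$,
$$
\frac{\|E_nr^Nf\|^2}{\|r^Nf\|^2}\ge\frac{\|E_nf\|^2}{\|f\|^2},
$$
since $r^N$ shrinks the low degrees less than the high ones. Let $M$ be a finite dimensional subspace of the range of $C$. By the minimax principle, the eigenvalues of the compression of $E_n$ to $r^NM$ dominate those of its compression to $M$. Letting $M$ increase, we obtain
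$$
\operatorname{trace}(P_VE_n)\ge\operatorname{trace}(PE_n).
$$
So (5.3) gives $\liminf\tau_{H_V}(n)/n\ge\ell$, and $\ell\to\alpha(V)$ as $t\uparrow1$. ∎

*Proof of Theorem D.* The first assertion is Proposition 5.2. Now let $d=2$. Expand the resolvents and use the orthogonality of the monomials on the sphere, with $\int|\zeta^\beta|^2d\sigma=\beta!/(|\beta|+1)!$. For any module with trace class defect this gives
$$
\int\operatorname{trace}F(r\zeta)\,d\sigma(\zeta)=\sum_{n\ge0}\frac{r^{2n}}{n+1}\operatorname{trace}\phi^n(D).\tag{5.4}
$$
Let $I(r)$ be this quantity for $H_V$, and put
$$
\Lambda(r)=\sum_{n\ge0}\frac{r^{2n}}{n+1}=-r^{-2}\log(1-r^2).
$$
The weights $r^{2n}/(n+1)$ decrease in $n$, and $\Lambda(r)\to\infty$. Summation by parts and Proposition 5.2 therefore give
$$
\liminf_{r\uparrow1}\frac{I(r)}{\Lambda(r)}\ge\liminf_{n\to\infty}\frac{\tau_{H_V}(n)}n\ge\alpha(V).
$$
This settles the case of infinite area.

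If the area is finite, then $\operatorname{trace}\phi^n(D)=\alpha(V)$ for the Hardy module. Proposition 5.1 and (5.4) then give $I(r)\le\alpha(V)\Lambda(r)$ for every $r$. ∎

## 6. Examples

**Example 6.1.** Let $V=\{z_1=c\}\subseteq B_2$ with $0<c<1$, so that $\alpha(V)=1-c^2$. Here $Z_1=c$, and $Z_2$ is $\sqrt{1-c^2}$ times the unilateral shift. The defect operator has rank one, and Proposition 2.3 yields
$$
\psi(z)=\frac{c-z_1}{1-cz_1}.
$$
Thus $\psi(0)^2=1-\alpha(V)$, and the Schwarz lemma shows that no contractive multiplier vanishing on $V$ is larger at $0$. So the estimate in Theorem B is sharp.

For an arbitrary curve, the Schwarz lemma and Theorem B give $\alpha(V)\ge1-\operatorname{dist}(0,V)^2$. This recovers the lower area bound of Alexander and Osserman [1] in the case of complex curves.

**Example 6.2.** Let $0<c_j\uparrow1$ with $\sum(1-c_j)=\infty$, and let $Y$ be the union of the hyperplanes $\{z_1=c_j\}$ in $B_d$. We claim that a bounded holomorphic function $f$ vanishing on $Y$ is zero.

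Write $f=\sum_\beta f_\beta(z_1)(z_2,\dots,z_d)^\beta$. Cauchy's estimates give $|f_\beta(z_1)|\le C_\beta(1-|z_1|^2)^{-|\beta|/2}$. On the disc $|z_1-\frac12|<\frac12$ one has $1-|z_1|^2\ge|1-z_1|^2$, so $(1-z_1)^{|\beta|}f_\beta$ is bounded there. Its zeros violate the Blaschke condition, and hence $f_\beta=0$.

Take $d=2$, and let $w(r)$ be a positive weight decreasing to $0$ as $r\uparrow1$. The $c_j$ can be chosen with $\sum w(c_j)(1-c_j)<\infty$, and then $\int_Yw(|z|)\,dA<\infty$. So no such weighted condition can replace finite area.

For $d\ge3$ and $c_j=1-1/(j+1)$, the hypersurface $Y$ has finite volume. Thus Theorem B has no analogue in higher dimension, in agreement with [9].

**Example 6.3.** If $V$ is a union of $m$ lines through $0$ in $B_2$, then $H_V$ is graded and $\alpha(V)=m=\mu(H_V)$. Theorem D then says that the trace and the rank of $1-\phi^n(1)$ grow at the same rate.

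For the line of Example 6.1 we have $\mu(H_V)=1$, while $\alpha(V)=1-c^2$. For the graph of the exponential function, considered in [4, Example 9.3], there are no polynomial relations at all, and the rank grows like $n^2/2$. That curve has finite area in the ball, and Theorem D recovers the area from the trace.

**Problems.** Suppose that $\sum T_i^*T_i=1$ and $\operatorname{trace}D<\infty$. Is $\operatorname{trace}D$ always a sum of the numbers $\alpha(V_j)$ with integer coefficients, where the $V_j$ are the curves in $\operatorname{sp}(H)$? For the quotient modules $H_V$, does $\tau_{H_V}(n)/n$ converge when $d=2$? When $d\ge3$, can its lower limit exceed $\alpha(V)$?
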